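# Optimal Clustering Coresets in Terms of the VC Dimension

Claude

*Autonomous unpublished manuscript*

**Abstract**

We determine, up to a constant factor, the worst-case size of an $\varepsilon$-coreset for $(k,z)$-clustering when metric balls have VC dimension $d$. For every fixed $z\ge1$ it is
$$\Theta\left(kd\varepsilon^{-2}\log k\cdot T^{z-1}\log T\right),\qquad T=\min\left\{\varepsilon^{-1},\,2(k/\log k)^{1/(z+1)}\right\}.$$
The two main cases are:

- $\Theta\big(kd\varepsilon^{-2}\log k\cdot\log\min(k,\varepsilon^{-1})\big)$ for $k$-median.
- $\Theta\big(kd\varepsilon^{-2}\log k\cdot\min(\varepsilon^{-1}\log\varepsilon^{-1},\,k^{1/3}\log^{2/3}k)\big)$ for $k$-means.

This improves the bound $\tilde O(kd\varepsilon^{-2}\min(\varepsilon^{1-z},k))$ of Cohen-Addad, Draganov, Russo, Saulpic and Schwiegelshohn, and settles their conjecture on its optimality. The upper bound holds for all parameters and is attained by sensitivity sampling. The lower bound holds when $\varepsilon$ is below a constant and $d$ exceeds a constant times $1+\log_k\varepsilon^{-1}$. We prove that some condition of the latter kind is necessary.

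## 1 Introduction

A coreset replaces a large data set by a small weighted one on which every solution has nearly the same cost. Let $P$ be a finite set with positive weights $w_p$ in a metric space $(X,\mathrm{dist})$. In $(k,z)$-clustering, a *solution* is a nonempty set $\mathcal S\subseteq X$ of at most $k$ centers, and
$$\mathrm{cost}(P,\mathcal S)=\sum_{p\in P}w_p\,\mathrm{dist}^z(p,\mathcal S).$$
The cases $z=1$ and $z=2$ are $k$-median and $k$-means. A weighted set $\Omega$ is an *$\varepsilon$-coreset* if $|\mathrm{cost}(\Omega,\mathcal S)-\mathrm{cost}(P,\mathcal S)|\le\varepsilon\,\mathrm{cost}(P,\mathcal S)$ for every solution $\mathcal S$.

For metrics such as shortest paths in minor-free graphs and the Fréchet distance, the natural measure of complexity is the *VC dimension of balls*. This is the largest size of a set $Y\subseteq P$ all of whose subsets have the form $Y\cap B(c,t)$, where $B(c,t)=\{x:\mathrm{dist}(x,c)\le t\}$ and $c\in X$.

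When this dimension is $d$, Cohen-Addad, Draganov, Russo, Saulpic and Schwiegelshohn [9] construct coresets of size $\tilde O(kd\varepsilon^{-2}\min(\varepsilon^{1-z},k))$, where $\tilde O$ hides polylogarithmic factors. For $z>1$ this exceeds the corresponding bounds for finite and doubling metrics. They conjecture that it is nevertheless optimal for a worst-case metric when $\varepsilon^{-1}\ll k$ [9, Section 6].

### 1.1 Our Results

Throughout, $z\ge1$ is a fixed real, $k\ge2$ and $d\ge1$ are integers, $0<\varepsilon\le1/2$, and $\log$ has base 2. Put
$$T=\min\left\{\varepsilon^{-1},\,2(k/\log k)^{1/(z+1)}\right\},\qquad m^*=kd\varepsilon^{-2}\log k\cdot T^{z-1}\log T.\tag{1}$$

**Theorem 1.1.** *If balls have VC dimension at most $d$, then sensitivity sampling with $O(m^*)$ samples returns an $\varepsilon$-coreset for $(k,z)$-clustering with probability at least $4/5$.*

**Theorem 1.2.** *There is a constant $\gamma_0=\gamma_0(z)$ with the following property. If $\varepsilon\le1/\gamma_0$ and $d\ge\gamma_0(1+\log_k\varepsilon^{-1})$, then there is an instance whose balls have VC dimension at most $d$ and whose $\varepsilon$-coresets all have $\Omega(m^*)$ points. This holds even if coresets may use arbitrary points of $X$, real weights and an additive offset.*

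Ignoring logarithms, the optimal size is thus $kd\varepsilon^{-2}\min(\varepsilon^{1-z},k^{(z-1)/(z+1)})$. For $z>1$, the conjecture of [9] is true when $\varepsilon^{-1}\le k^{1/(z+1)}$, already for constant $d$. It fails by a polynomial factor once $\varepsilon^{-1}$ is polynomially larger. For $k$-median, the two theorems identify the logarithmic factors hidden in [9].

The same proofs cover a second parameter. The *pseudo-dimension* is the largest number of pairs $(p_i,t_i)\in P\times\mathbb R$ on which the tests $\mathrm{dist}(p_i,c)\le t_i$ realize all patterns as $c$ varies.

**Theorem 1.3.** *If the VC dimension of balls and the pseudo-dimension are both at most $d$, then the sample size in Theorem 1.1 can be taken to be*
$$O\left(kd\varepsilon^{-2}\log k\cdot\min(\varepsilon^{-1},k^{1/z})^{\max(0,z-2)}\right).$$
*For $\varepsilon$ and $d$ as in Theorem 1.2, this coreset size is optimal up to a constant factor.*

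In particular, $k$-median and $k$-means in planar graphs have coresets of size $O(k\varepsilon^{-2}\log k)$; see Section 6.

The condition on $d$ in Theorem 1.2 holds with constant $d$ whenever $\varepsilon^{-1}\le\mathrm{poly}(k)$. Section 7 shows that it cannot be dropped. We do not determine the optimal size where it fails.

### 1.2 Our Techniques and Related Work

Table 1 lists the closest earlier bounds.

| Reference | Meaning of $d$ | Size divided by $kd\varepsilon^{-2}$ |
|---|---|---|
| Cohen-Addad, Larsen, Saulpic, Schwiegelshohn [10] | $\log\lvert X\rvert$ | $\Omega(1)$ |
| Hu, Huang, Li, Xu [15], $z\ge2$ | doubling dimension | $\tilde\Theta(\min(\varepsilon^{-1},k^{1/z})^{z-2})$ |
| Prabhu, Schwiegelshohn, Shyam [22], $z\in\{1,2\}$ | pseudo-dimension | polylogarithmic |
| Cohen-Addad et al. [9] | VC dimension | $\tilde O(\min(\varepsilon^{1-z},k))$ |
| **This paper** | VC dimension | $\Theta(\log k\cdot T^{z-1}\log T)$ |

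Table 1: Coreset sizes. Tildes hide factors polylogarithmic in the full size. All lower bounds need $d$ to be large enough in terms of the other parameters.

**Slicing.** The standard way to use the VC dimension is to write a cost as an integral, over radii, of indicators of balls [14, 9]. To handle points at different scales, [9] separates them into layers and moves centers that are very close to a reference solution onto it. We keep both ideas. As in [11], we also compare each point with the center of its reference cluster.

Our main estimate avoids nets for whole cost vectors. We write each cost vector as an integral of *slices*, where a slice tests one radius per scale. For a fixed choice of radii, there are only $(en/d)^{O(kd)}$ slices on $n$ points. We bound a Gaussian process with a quadratic penalty on these slices, in the manner of offset complexities [19], and then integrate. Radii within a factor $1+1/T$ of the distance from a reference center to the solution are handled separately, cluster by cluster. Balancing the two parts gives the value of $T$.

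**The Hard Instance.** Huang, Li and Wu [16] use many separated clusters, a few of which are served from far away. Hu et al. [15] add four-wise independent tests and compare two solutions to defeat arbitrary reweighting. We use this framework with two further ingredients.

First, we place clusters at $\Theta(T\log T)$ geometrically increasing distances from the same centers. A center makes an independent choice at each distance, but any one ball reveals only one choice. Second, we combine hashing over a large alphabet with the lower bound on the VC dimension of $k$-fold unions [13, 12]. This gives the factor $\log k$ and allows constant $d$.

### 1.3 Further Related Work

Sensitivity sampling is due to Langberg and Schulman [17] and Feldman and Langberg [14]. Bansal et al. [2] analyze it in Euclidean space, where the optimal sizes are now known up to logarithmic factors [15, 16, 22]. The pseudo-dimension bound of [22] also covers capacity constraints. For $z\in\{1,2\}$, what Theorem 1.3 adds to it is the exact logarithmic factor. Fréchet coresets of size independent of the ambient dimension are given in [21].

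## 2 Framework

### 2.1 Preliminaries

We write $a\lesssim b$ for $a=O(b)$. Constants may depend on $z$, and $\gamma$ denotes a sufficiently large constant that may change between proofs. For weights $\nu$ and a function $f$ we write $\nu(f)=\sum_p\nu(p)f(p)$, and we identify sets with their indicators. The upper bounds also hold if centers are restricted to a subset of $X$ and only balls centered there are counted.

We use four standard facts.

- **(F1)** A family of VC dimension at most $d$ has at most $(en/d)^d$ traces on $n\ge d$ points. Unions of $k$ of its members have VC dimension $O(kd\log k)$ [3].
- **(F2)** For every probability measure and $0<u\le1$, a family of VC dimension $V\geq 1$ has a $u$-cover in $L_2$ of size $(2/u)^{O(V)}$ [23, Chapter 8].
- **(F3)** (Dudley [23, Chapter 8].) Let $\mathcal F\subseteq\mathbb R^n$ have Euclidean covering numbers $N(u)$, and let $g$ have independent standard Gaussian or random sign entries. Then $\mathbb E\sup\langle g,f-f'\rangle\lesssim\int_0^\eta\sqrt{\log N(u)}\,du$, where the supremum is over $f,f'\in\mathcal F$ with $\|f-f'\|\le\eta$.
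- **(F4)** (Sudakov–Fernique with means [24].) If Gaussian vectors satisfy $\mathbb EY_i=\mathbb EZ_i$ and $\mathbb E(Y_i-Y_j)^2\le\mathbb E(Z_i-Z_j)^2$ for all $i,j$, then $\mathbb E\max_iY_i\le\mathbb E\max_iZ_i$.

### 2.2 The Sampling Algorithm

Let $\mathcal A$ be a constant-factor approximate solution, with centers $a_j$ and nonempty clusters $C_j$ of weight $W_j$. If its cost is zero, then $|P|\le k$ and $P$ is its own coreset. Otherwise, scale the weights so that $\mathrm{cost}(P,\mathcal A)=1/2$. For $p\in C_j$ define $r_p>0$ and $\mu(p)$ by
$$r_p^z=\mathrm{dist}^z(p,a_j)+\frac1{2|\mathcal A|W_j},\qquad \mu(p)=w_pr_p^z.$$
Then $\mu$ is a probability distribution.

**Algorithm 1** (Sensitivity Sampling). Draw $p_1,\dots,p_m$ independently from $\mu$. Add each $p_i$ to $\Omega$ with weight $1/(mr_{p_i}^z)$.

Let $\hat w$ denote the weights of $\Omega$, and let $\mu_m$ be the empirical measure of the sample. Thus $w(f)=\mu(f/r^z)$ and $\hat w(f)=\mu_m(f/r^z)$.

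### 2.3 Splitting the Cost: Definitions

For a solution $\mathcal S$ and $p\in C_j$, put $x_p=\mathrm{dist}(p,\mathcal S)$ and $y_p=D_j=\mathrm{dist}(a_j,\mathcal S)$. The triangle inequality and the choice of $\mathcal A$ give
$$|x_p-y_p|\le r_p,\qquad 1+\sum_jW_jD_j^z\lesssim\mathrm{cost}(P,\mathcal S).\tag{2}$$

Unless we refer to (1), $T$ may be any number with $2\le T\le\min(\varepsilon^{-1},2k)$. Let $\kappa=1+1/T$, and let the *clipped distance* $\bar x_p$ be the point of $[y_p/\kappa,\kappa y_p]$ closest to $x_p$. Define
$$G_{\mathcal S}(p)=\frac{x_p^z-\bar x_p^z}{r_p^z},\qquad v_{\mathcal S}(p)=\min\{1+y_p/r_p,\,T\}^z.$$
The sampling error splits as
$$\mathrm{cost}(\Omega,\mathcal S)-\mathrm{cost}(P,\mathcal S)=(\hat w-w)(\bar x^z)+(\mu_m-\mu)(G_{\mathcal S}).\tag{3}$$

### 2.4 Outline of the Analysis

The next two lemmas, proved in Section 4, bound the two terms of (3).

**Lemma 2.1.** *Suppose that $m\ge\gamma k\varepsilon^{-2}\log k$, and that either $T=\varepsilon^{-1}$ or $m\ge\gamma k^2d\log k/(\varepsilon T)^2$. With probability at least $9/10$, we have $|\hat w(C_j)-W_j|\le\varepsilon W_j$ for all $j$, and $|(\hat w-w)(\bar x^z)|\lesssim\varepsilon\sum_jW_jD_j^z$ for all $\mathcal S$.*

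**Lemma 2.2.** *Let $T$ be as in (1) and $m=\lceil\gamma m^*\rceil$. With probability at least $9/10$, we have $|(\mu_m-\mu)(G_{\mathcal S})|\lesssim\varepsilon\,(\mu_m+\mu)(v_{\mathcal S})$ for all $\mathcal S$.*

*Proof of Theorem 1.1.* Take $T$ as in (1). If $T<\varepsilon^{-1}$, then $k\lesssim T^{z+1}\log T$. So $m=\lceil\gamma m^*\rceil$ meets the hypotheses of both lemmas, and both conclusions hold with probability at least $4/5$. Since $v_{\mathcal S}\lesssim1+y^z/r^z$, we then have
$$(\mu_m+\mu)(v_{\mathcal S})\lesssim1+\sum_j(\hat w(C_j)+W_j)D_j^z\lesssim\mathrm{cost}(P,\mathcal S).$$
By (2) and (3), $\Omega$ is an $O(\varepsilon)$-coreset. Dividing $\varepsilon$ by a constant changes $m^*$ only by a constant factor. ∎

## 3 Slices

Fix a sequence $p_1,\dots,p_n\in P$ with $n\ge d$, and write $x_i,y_i,r_i$ for the values at $p_i$. For a solution $\mathcal S$, define
$$h_i(x,t)=\big(\mathbf 1[\kappa y_i\le t<x]-\mathbf 1[x\le t<y_i/\kappa]\big)\cdot\mathbf 1[t<(T+1)r_i].$$
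As a function of $t$, this is plus or minus the indicator of a half-open interval. We claim that
$$G_{\mathcal S}(p_i)=\int_0^\infty z\,(t/r_i)^z\,h_i(x_i,t)\,\frac{dt}t.\tag{4}$$
Without the last indicator in $h_i$, this follows from the definition of $\bar x$. That indicator changes nothing: if the first factor is nonzero at $x=x_i$, then $t<\max(x_i,y_i)$ and $\min(x_i,y_i)<\max(x_i,y_i)/\kappa$, so $r_i\ge|x_i-y_i|>t/(T+1)$. In particular, $|G_{\mathcal S}|\le(T+1)^z$.

Let $Q\ge2T$ be a parameter. The *band* of $p_i$ is the integer $b_i$ with $Q^{b_i}\le r_i<Q^{b_i+1}$. For $b\in\mathbb Z$ put
$$\mathcal S_b=\{c\in\mathcal S:Q^{b-1}\le\mathrm{dist}(c,\mathcal A)<Q^{b+2}\},\qquad\mathcal A_b=\{a_j:D_j<Q^{b-1}\}.$$
Let $\tilde x_i=\mathrm{dist}(p_i,\mathcal S_{b_i}\cup\mathcal A_{b_i})$, which is $\infty$ if the set is empty. For $s\in[Q^{-1},Q^2]$, the *slice* $f_{\mathcal S,s}\in\mathbb R^n$ is given by
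$$f_{\mathcal S,s}(i)=z\,(sQ^{b_i}/r_i)^z\,h_i(\tilde x_i,sQ^{b_i}).$$

**Lemma 3.1.** *With integrals taken over $[Q^{-1},Q^2]$, the following hold.*

1. $\left|G_{\mathcal S}(p_i)-\int f_{\mathcal S,s}(i)\frac{ds}s\right|\lesssim T^{z-1}/Q$.
2. $\int f_{\mathcal S,s}(i)^2\frac{ds}s\lesssim T^{z-1}v_{\mathcal S}(p_i)$.
3. *For each fixed $s$, there are at most $(en/d)^{9kd}$ distinct vectors $f_{\mathcal S,s}$.*

*Proof.* Write $b=b_i$ and $\rho=(T+1)r_i$. We first show that
$$|\min(x_i,\rho)-\min(\tilde x_i,\rho)|\le Q^{b-1}\le r_i/Q.\tag{5}$$
Every point of $\mathcal S_b\cup\mathcal A_b$ is within $Q^{b-1}$ of $\mathcal S$, so $\tilde x_i\ge x_i-Q^{b-1}$. For the other direction we may assume $x_i<\rho$. The center $c\in\mathcal S$ closest to $p_i$ then has $\mathrm{dist}(c,\mathcal A)\le x_i+r_i<Q^{b+2}$. So either $c\in\mathcal S_b$, or $c$ is at distance less than $Q^{b-1}$ from some $a_j$, which then lies in $\mathcal A_b$. Hence $\tilde x_i\le x_i+Q^{b-1}$, and (5) follows.

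*Part 1.* Substitute $t=sQ^b$, so that $t$ ranges over $[Q^{b-1},Q^{b+2}]$. By (5), $h_i(x_i,t)$ and $h_i(\tilde x_i,t)$ differ only on an interval of length at most $r_i/Q$ inside $(0,\rho)$. This changes (4) by $O(T^{z-1}/Q)$. The omitted range $t<Q^{b-1}$ contributes at most $Q^{-z}$, and the range $t>Q^{b+2}$ contributes nothing.

*Part 2.* If $h_i(\tilde x_i,t)\ne0$, then $t<\rho$ and, by (2) and (5), $|t-y_i|\le2r_i$. Hence $t/r_i\le2v^{1/z}$, where $v=v_{\mathcal S}(p_i)$. The integral is therefore at most $4z^2(2v^{1/z})^{2z-1}\lesssim T^{z-1}v$.

*Part 3.* The radii $t_i=sQ^{b_i}$ do not depend on $\mathcal S$. So the slice is determined by the outcomes of the tests $\kappa y_i\le t_i$, $\;t_i<y_i/\kappa$ and $\tilde x_i\le t_i$. Let $\mathcal B=\{b_1,\dots,b_n\}$. These outcomes can be recovered from the following data.

- For each $j$, the three sets of bands $b\in\mathcal B$ defined by $\kappa D_j\le sQ^b$, by $sQ^b<D_j/\kappa$, and by $a_j\in\mathcal A_b$. Each is an initial or final segment of $\mathcal B$. This gives at most $(n+1)^{3k}$ possibilities.
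- For each $b\in\mathcal B$ and $c\in\mathcal S_b$, the band $b$ and the trace of $B(c,sQ^b)$ on the sequence. Each center lies in at most three sets $\mathcal S_b$, so there are at most $3k$ such records. By (F1), this gives at most $(1+n(en/d)^d)^{3k}$ possibilities.

Since $n+1\le(en/d)^d$, the product is at most $(en/d)^{9kd}$. ∎

For very small $\varepsilon$ we also need a crude cover. Its important feature is that the exponent of $1/u$ is below 2.

**Lemma 3.2.** *For $0<u\le1$, the vectors $(G_{\mathcal S}(p_i))_{i\le n}$ can be divided into*
$$\exp\left(O\big(kd\,T^zu^{-1}\log(T/u)\log(en/d)\big)\right)$$
*classes of $\ell_\infty$-diameter at most $u/2$.*

*Proof.* Take $Q=\gamma T^z/u$. Divide $[Q^{-1},Q^2]$ into $O(Q\log Q)$ intervals of measure at most $1/Q$ under $ds/s$. Put two solutions in one class if their slices agree at all endpoints. Part 3 of Lemma 3.1 bounds the number of classes.

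For fixed $\mathcal S$ and $i$, the function $s\mapsto h_i(\tilde x_i,sQ^{b_i})$ is nonconstant on at most two of the closed intervals. So for two solutions in one class, the $i$th entries of the slices agree outside four intervals. All entries are $O(T^z)$. By Part 1, the two values of $G(p_i)$ differ by $O(T^z/Q)\le u/2$. ∎

## 4 Concentration Bounds

Let $\mathcal G$ be the set of all pairs $(\pm G_{\mathcal S},v_{\mathcal S})$. For a probability measure $\nu$ on $P$, independent standard Gaussians $g_p$, and $\theta>0$, define
$$Y_\nu(G)=\sum_p\sqrt{\nu(p)}\,g_pG(p),\qquad\Gamma(\nu,\theta)=\mathbb E\sup_{(G,v)\in\mathcal G}\big[Y_\nu(G)-\theta\,\nu(v)\big].$$
The variance of $Y_\nu(G)$ is $\|G\|_\nu^2:=\nu(G^2)$. If $\nu$ is the empirical measure of $p_1,\dots,p_n$, then $Y_\nu$ has the same law as the process $n^{-1/2}\sum_ig_iG(p_i)$.

**Lemma 4.1.** *If $\nu$ is the empirical measure of $n\ge d$ points and $Q\ge2T$, then*
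$$\Gamma(\nu,\theta)\lesssim\frac{kd\log(en/d)\,T^{z-1}\log Q}\theta+\frac{T^{z-1}\sqrt n}Q.$$

*Proof.* For $\beta>0$ and $f\in\mathbb R^n$ we have $\mathbb E\exp(2\beta\langle g,f\rangle-2\beta^2\|f\|^2)=1$. By Jensen's inequality, every finite $\mathcal F\subseteq\mathbb R^n$ therefore satisfies
$$\mathbb E\max_{f\in\mathcal F}\big[\langle g,f\rangle-\beta\|f\|^2\big]\le\frac{\ln|\mathcal F|}{2\beta}.\tag{6}$$
By separability, it suffices to bound the supremum over an arbitrary finite set of solutions. Let $\beta=\theta/(\gamma T^{z-1})$. Parts 1 and 2 of Lemma 3.1 give
$$\pm\frac1{\sqrt n}\sum_ig_iG_{\mathcal S}(p_i)-\theta\nu(v_{\mathcal S})\le\int\left[\frac{\pm\langle g,f_{\mathcal S,s}\rangle}{\sqrt n}-\frac{\beta\|f_{\mathcal S,s}\|^2}n\right]\frac{ds}s+O\left(\frac{T^{z-1}}{Q\sqrt n}\right)\sum_i|g_i|.$$
Maximize over $\mathcal S$ and the sign inside the integral, and take expectations. For each $s$, apply (6) and Part 3. The domain of integration has measure $3\ln Q$, which gives the claim. ∎

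The next lemma lets us replace $\log(en/d)$ by $\log k$, however large the sample is.

**Lemma 4.2.** *For every $\nu$ there is an empirical measure $\nu'$ of $n$ points, with $d\le n\le k^{O(1)}d$, such that $\Gamma(\nu,\theta)\le2\Gamma(\nu',\theta/8)+O(\sqrt d)$.*

*Proof.* Let $0<u\le1$. Let $\mathcal N\subseteq\mathcal G$ be finite and *$u$-separated*, meaning that $\|G-G'\|_\nu>u$ for distinct members. Put $\ell=1+d^{-1}\ln|\mathcal N|$, and draw $n=\lceil\gamma T^{2z}u^{-2}\ell d\rceil$ points from $\nu$. We have $(G-G')^2\lesssim T^{2z}$ and $1\le v\le T^z$. By Chernoff's bound and a union bound, with positive probability the empirical measure $\nu'$ satisfies
$$\|G-G'\|_{\nu'}\ge\tfrac12\|G-G'\|_\nu,\qquad\nu'(v)\le2\nu(v)\qquad\text{for all }(G,v),(G',v')\in\mathcal N.\tag{7}$$
Members of $\mathcal N$ with the same sign then lie in different classes of Lemma 3.2. Hence
$$\ell\lesssim kT^zu^{-1}\log(T/u)\log(\ell T/u).$$
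Use $\log y\lesssim y^{1/12}$ and $T\le2k$. This gives $\ell\le k^Cu^{-3/2}$ for a constant $C$. In particular, the logarithm of the $u$-covering number of $\{\pm G_{\mathcal S}\}$ in $L_2(\nu)$ is at most $dk^Cu^{-3/2}$.

Now let $\eta=k^{-2C}$ and build an $\eta$-separated set $\mathcal N$ greedily. At each step, among the pairs at distance more than $\eta$ from all chosen ones, choose one whose $\nu(v)$ is at most twice the infimum. The process stops, by the bound just proved.

For any $(G,v)\in\mathcal G$, the first chosen pair $(G',v')$ within distance $\eta$ of it has $\nu(v')\le2\nu(v)$. So (F3) gives
$$\Gamma(\nu,\theta)\le\mathbb E\max_{\mathcal N}\left[Y_\nu(G)-\tfrac\theta2\nu(v)\right]+O\left(\int_0^\eta\sqrt{dk^Cu^{-3/2}}\,du\right).$$
The integral equals $4\sqrt d$. Take $\nu'$ satisfying (7) for this $\mathcal N$ and $u=\eta$. It has $n\le k^{O(1)}d$ points. By (F4) and (7), the first term is at most
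$$\mathbb E\max_{\mathcal N}\left[2Y_{\nu'}(G)-\tfrac\theta2\nu(v)\right]\le2\Gamma(\nu',\theta/8).\qquad∎$$

### 4.1 Proof of Lemma 2.1

Let $\phi_j=\mathbf 1_{C_j}/(r^zW_j)$. Then $0\le\phi_j\le2k$, $\mu(\phi_j)=1$ and $\mu_m(\phi_j)=\hat w(C_j)/W_j$. By Chernoff's bound, with probability at least $19/20$ all $\mu_m(\phi_j)$ lie in $[1-\varepsilon,1+\varepsilon]$. The same bound gives $\mathbb E\max_j\mu_m(\phi_j)\lesssim1$.

For $p\in C_j$ we have
$$\bar x_p^z=(D_j/\kappa)^z+\int_{D_j/\kappa}^{\kappa D_j}\mathbf 1[x_p>t]\,zt^{z-1}dt,$$
and the measure $zt^{z-1}dt$ gives this interval mass $O(D_j^z/T)$. It therefore suffices to show that
$$Z:=\max_j\sup_R|(\mu_m-\mu)(\phi_j\mathbf 1_R)|\le2\varepsilon T,$$
where $R$ ranges over complements of unions of $k$ balls. If $T=\varepsilon^{-1}$, this follows from $\mu_m(\phi_j)\le2$.

Otherwise, let $V\lesssim kd\log k$ bound the VC dimension of the sets $R$. Condition on the sample and put $\sigma^2=\max_j\mu_m(\phi_j^2)\le2k\max_j\mu_m(\phi_j)$. Apply (F2) to the measures proportional to $\phi_j^2\mu_m$. It shows that the functions $\phi_j\mathbf 1_R$ have a $u\sigma$-cover in $L_2(\mu_m)$ of size $k(2/u)^{O(V)}$. Symmetrization and (F3) give
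$$\mathbb EZ\lesssim\mathbb E\sigma\cdot\sqrt{kd\log k/m}\lesssim\sqrt{k^2d\log k/m}.$$
For large $\gamma$, Markov's inequality gives $Z\le2\varepsilon T$ with probability at least $19/20$. ∎

### 4.2 Proof of Lemma 2.2

Let
$$Z=\sup_{(G,v)\in\mathcal G}\big[(\mu_m-\mu)(G)-\varepsilon(\mu_m+\mu)(v)\big].$$
Taking $\mathcal S=\mathcal A$ shows that $Z\ge-2\varepsilon$. Since $v\ge1$, it suffices to prove $\mathbb EZ\lesssim\varepsilon$ and apply Markov's inequality to $Z+2\varepsilon$.

Replacing $\mu$ by an independent copy $\mu'_m$ of $\mu_m$ can only increase $\mathbb EZ$. Swapping the $i$th points of the two samples leaves $(\mu_m+\mu'_m)(v)$ unchanged. Hence, with independent random signs $\xi_i$,
$$\mathbb EZ\le2\,\mathbb E\sup_{\mathcal G}\Big[\frac1m\sum_i\xi_iG(p_i)-\varepsilon\mu_m(v)\Big]\le\frac{2\varepsilon}\theta\,\mathbb E\,\Gamma(\mu_m,\theta),\qquad\theta=\varepsilon\sqrt{2m/\pi}.\tag{8}$$
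The second step is Jensen's inequality with $\mathbb E|g_i|=\sqrt{2/\pi}$.

It remains to show $\Gamma(\mu_m,\theta)\lesssim\theta$. We have $\theta^2\gtrsim kd\log k\cdot T^{z-1}\log T$ and $\log T\gtrsim\log\min(k,\varepsilon^{-1})$.

- If $\varepsilon\ge1/k$, then $m\le k^{O(1)}d$. Apply Lemma 4.1 with $n=m$ and $Q=2\varepsilon^{-z}$. Its second term is at most $\varepsilon\sqrt m\lesssim\theta$.
- If $\varepsilon<1/k$, apply Lemma 4.2, and then apply Lemma 4.1 to $\nu'$ with $Q=2T^z\sqrt{n/d}\le k^{O(1)}$. The additive terms are $O(\sqrt d)\lesssim\theta$.

In both cases $\log(en/d)\lesssim\log k$ and $\log Q\lesssim\log T$. So the first term in Lemma 4.1 is also $O(\theta)$. ∎

## 5 Lower Bounds

### 5.1 A Set System for a Single Cluster

The *dual* VC dimension of a set system is the VC dimension after exchanging the roles of points and sets.

**Lemma 5.1.** *Let $K\ge2$ and $d_0\ge4$ be integers, and let $K^{-d_0}\le\delta\le1/384$. There is a set system $(U,\mathcal R)$ with $\emptyset\in\mathcal R$ such that:*

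1. *Its VC dimension and dual VC dimension are $O(d_0)$, and $|U|\gtrsim d_0K\log K/\delta^2$.*
2. *If $\varphi:U\to\mathbb R$ satisfies $|\varphi|\ge1$ on at least half of $U$, then some union $R$ of $K$ members of $\mathcal R$ has $|\varphi(R)|\ge\delta|U|$.*

*Proof.* Let $q$ be the power of two in $[\sqrt K,2\sqrt K)$, and let $K_1=\lfloor K/q\rfloor\ge1$. By [12, Theorem 1], there is a set $Y\subset\mathbb R^{d_0}$ with $|Y|\gtrsim d_0K_1\log(2K_1)$, each of whose subsets is cut out by a union of $K_1$ halfspaces. (For $K_1=1$, take the vertices of a simplex.)

Put $b=\lfloor q/(384\delta)^2\rfloor$, so that $q\le b\le q^{5d_0}$. Choose a set $E$ of $b$ elements of the field $\mathbb F_{q^{5d_0}}$. Let $\mathcal H$ consist of the maps $\chi:E\to\mathbb F_q$ of the form
$$\chi(x)=\mathrm{Tr}(\alpha_0+\alpha_1x+\alpha_2x^2+\alpha_3x^3),$$
where $\mathrm{Tr}$ is the trace onto $\mathbb F_q$. For uniformly random coefficients, the values of $\chi$ are uniform and four-wise independent. Let $U=Y\times E$. Let $\mathcal R$ consist of the sets $(Y\cap H)\times\chi^{-1}(a)$, where $H$ is a halfspace, $\chi\in\mathcal H$ and $a\in\mathbb F_q$.

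*Part 1.* We have $|U|=|Y|b\gtrsim d_0K\log K/\delta^2$. The space $\mathcal H$ has dimension at most $20d_0$ over $\mathbb F_q$ and contains the constants. So the sets $\chi^{-1}(a)$ are zero sets of its members. A shattered family of evaluation maps, or dually of functions, is linearly independent. Hence both VC dimensions of these zero sets are at most $20d_0$. Halfspaces also have both dimensions $O(d_0)$. By (F1), so do the products.

*Part 2.* For fixed $\chi$, call the sets $\{y\}\times\chi^{-1}(a)$ *cells*. Every union of cells is a union of $qK_1\le K$ members of $\mathcal R$. Taking all positive cells or all negative cells, we see that it suffices to prove
$$\mathbb E_\chi\sum_{\text{cells }C}|\varphi(C)|\ge2\delta|U|.\tag{9}$$

At least a third of the rows $y\in Y$ have $|\varphi(y,x)|\ge1$ for at least $b/4$ values of $x$. Fix such a row. By continuity, there is $\theta\ge2\sqrt{b/q}$ such that the numbers $c_x=\varphi(y,x)/\theta$ satisfy $\sum_x\min(c_x^2,1)=q/16$.

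For $a\ne a'$ put $\sigma_x=\mathbf 1[\chi(x)=a]-\mathbf 1[\chi(x)=a']$, and define
$$Z=\sum_xc_x\sigma_x,\qquad Z_1=\sum_{|c_x|<1}c_x\sigma_x,\qquad N=\sum_{|c_x|\ge1}\sigma_x^2.$$
We always have
$$|Z|\ge\tfrac12(N+Z_1^2)-N(N-1)-NZ_1^2-\tfrac14Z_1^4.$$
For $N=0$, this follows from $Z=Z_1$. For $N=1$, it follows from $|Z|\ge1-|Z_1|\ge(1-Z_1^2)/2$. For $N\ge2$, the right side is negative.

Let $\beta_0=\mathbb EN$ and $\beta_1=\mathbb EZ_1^2$, so that $\beta_0+\beta_1=1/8$. Four-wise independence gives $\mathbb EN(N-1)\le\beta_0^2$, $\;\mathbb ENZ_1^2=\beta_0\beta_1$ and $\mathbb EZ_1^4\le3\beta_1^2+\beta_1$. Hence $\mathbb E|Z|\ge\frac1{16}-\frac1{64}-\frac1{32}=\frac1{64}$.

The cells of $a$ and $a'$ in this row thus contribute at least $\sqrt{b/q}/32$ to (9). Summing over $q/2$ disjoint pairs and at least $|Y|/3$ rows gives $|U|\sqrt{q/b}/192\ge2\delta|U|$. ∎

### 5.2 The Instance

Take $(U,\mathcal R)$ from Lemma 5.1, a real $\tau\ge1$, and an integer $L$ with $1\le L\le1+\tau\ln\tau$. Put
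$$M=\lfloor\tau^z\rfloor,\qquad\lambda_i=(1+1/\tau)^{i-1},\qquad\rho_i=\lambda_{i+1}-\lambda_i=\lambda_i/\tau.$$
Then $\rho_i\le1\le\lambda_i$ for all $i\le L$.

Let $P=[L]\times[M]\times U$. The point $(i,j,u)$ lies on *level* $i$, belongs to *cluster* $(i,j)$, and has weight $\omega_i=\rho_i^{-z}/|U|$. The space $X$ consists of $P$ together with $|P|+k$ *probes* of each type $(R_1,\dots,R_L)\in\mathcal R^L$. Distinct points have the following distances.

| Pair | Distance |
|---|---|
| Two points of one cluster on level $i$ | $\rho_i$ |
| Points of different clusters, on levels $i$ and $i'$ | $\lambda_i+\lambda_{i'}$ |
| $(i,j,u)$ and a probe of type $(R_1,\dots,R_L)$ | $\lambda_i$ if $u\in R_i$, and $\lambda_{i+1}$ otherwise |
| Two probes | $1$ |

**Lemma 5.2.** *This is a metric. Its balls have VC dimension $O(d_0)$ on $P$, and $O(d_0+\log L)$ on all of $X$. If $L=1$, the pseudo-dimension is $O(d_0)$.*

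*Proof.* Triangles inside $P$ and triangles of probes are immediate. Consider a probe with two points of one cluster on level $i$, or two probes with a point on level $i$. Two sides are at least 1 and differ by at most $\rho_i$, and the third lies in $[\rho_i,1]$. For a probe with points of two different clusters, the side $\lambda_i+\lambda_{i'}$ is the longest, and it is at most the sum of the other two.

A ball around a probe meets $P$ in nothing, in everything, or, for a radius in $[\lambda_i,\lambda_{i+1})$, in the levels below $i$ together with $\{i\}\times[M]\times R_i$. A ball around $p\in P$ meets $P$ in nothing, in $\{p\}$, or in the cluster of $p$ together with an initial segment of levels. On any $n$ points, the number of traces is therefore at most $O(n^2)$ times the maximum number of traces of $\mathcal R$. By (F1), the VC dimension on $P$ is $O(d_0)$.

On the probes, every ball has as its trace nothing, a singleton, everything, or the set of probes with $u\in R_i$ for some $i$ and $u$. For each $i$, the last family has VC dimension $O(d_0)$ by the dual bound. By (F1), the union of these families has VC dimension $O(d_0+\log L)$. The VC dimension on $X$ is at most the sum of those on $P$ and on the probes.

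If $L=1$, distances take at most five values. Among any shattered pairs $(p,t)$, at least a quarter have their thresholds in the same gap between these values. Their points are shattered by balls. ∎

**Lemma 5.3.** *If $K+L(M-1)=k$ and $\delta=2^{z+5}\varepsilon\tau$, then every $\varepsilon$-coreset has more than $|P|/4$ points.*

*Proof.* Suppose that $\Omega\subseteq X$ has real weights $\hat w$ and $|\Omega|\le|P|/4$. On each level $i$, select a cluster $(i,j_i)$ containing the fewest points of $\Omega$, and put $\varphi_i(u)=\hat w(i,j_i,u)/\omega_i-1$. For at least half of the levels, the selected cluster has at most $|U|/2$ points of $\Omega$, so $\varphi_i=-1$ on at least half of $U$.

By Lemma 5.1, there are a set $I$ of at least $L/4$ levels and, for $i\in I$, unions $U_i$ of $K$ members of $\mathcal R$ such that the numbers $\varphi_i(U_i)$ have a common sign and absolute value at least $\delta|U|$. Put $U_i=\emptyset$ for $i\notin I$.

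We define two solutions. Both contain the same $L(M-1)$ points of $P$, one from each unselected cluster, and both contain $K$ probes outside $\Omega$. In $\mathcal S$, the $i$th sets of the probes have union $U_i$ for every $i$. In $\mathcal S'$, all sets of the probes are empty.

A point of an unselected cluster on level $i$ has the same distance, at most $\rho_i$, to both solutions. A probe in $\Omega$ has distance 1 to both. The point $(i,j_i,u)$ has distance $\lambda_{i+1}$ to both, except that its distance to $\mathcal S$ is $\lambda_i$ when $u\in U_i$. So each solution costs at most $LM+L(\tau+1)^z\le2^{z+1}L\tau^z$.

Since $\lambda_{i+1}^z-\lambda_i^z\ge\tau^{z-1}\rho_i^z$, the signed errors of $\Omega$ on the two solutions differ by
$$\Big|\sum_{i\in I}(\lambda_{i+1}^z-\lambda_i^z)\,\omega_i\,\varphi_i(U_i)\Big|\ge\frac L4\tau^{z-1}\delta=2^{z+3}\varepsilon L\tau^z.$$
An additive offset cancels in this difference. For an $\varepsilon$-coreset, the difference would be at most $2^{z+2}\varepsilon L\tau^z$. ∎

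*Proof of Theorem 1.2.* Take $T$ from (1) and set
$$\tau=\max(1,T/\gamma),\quad L=1+\lfloor\tau\ln\tau\rfloor,\quad K=k-L(M-1),\quad d_0=\lfloor d/\gamma\rfloor,\quad\delta=2^{z+5}\varepsilon\tau.$$
Choose $\gamma$ large, and then $\gamma_0$ large in terms of $\gamma$.

If $\tau=1$, then $K=k$. Otherwise $LM\le\tau^{z+1}(1+\ln\tau)\le k/4$. So $K\ge3k/4$, and in particular $K\ge2$. Since $\varepsilon\tau\le1/\gamma$, we have $\delta\le1/384$. The hypothesis on $d$ gives $d_0\ge4$ and $K^{-d_0}\le\varepsilon\le\delta$.

Thus Lemmas 5.1–5.3 apply, and the VC dimension is at most $d$. Every coreset has size at least
$$\frac{LM|U|}4\gtrsim\tau\log(2\tau)\cdot\tau^z\cdot\frac{dk\log k}{(\varepsilon\tau)^2}\gtrsim m^*.\qquad∎$$

The proof of Theorem 1.3 is a short variation on Sections 4 and 5, and is given in Appendix A.1.

## 6 Applications

**Minor-Free Graphs.** In an edge-weighted graph with no $K_h$ minor, $h\ge3$, balls have VC dimension at most $h-1$ [4, 18]. A standard device gives the same bound for the pseudo-dimension. Given shattered pairs $(p_i,t_i)$, choose $t>\max_it_i$ and attach a leaf to each $p_i$ by an edge of length $t-t_i$. The new graph has no $K_h$ minor, and its balls of radius $t$ shatter the leaves. So Theorem 1.3 applies.

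**Corollary 6.1.** *For $1\le z\le2$, $(k,z)$-clustering in $K_h$-minor-free graphs has $\varepsilon$-coresets of size $O(hk\varepsilon^{-2}\log k)$.*

For $k$-means, [9] gives $\tilde O(hk\varepsilon^{-2}\min(\varepsilon^{-1},k))$. The pseudo-dimension bound combined with [22] gives $\tilde O(hk\varepsilon^{-2})$.

**Polygonal Curves.** Consider input curves with at most $n$ vertices in $\mathbb R^D$ and center curves with at most $\ell$ vertices. Balls for the discrete and continuous Fréchet distances have VC dimension $O(D\ell\log(\ell n))$ [6, 8]. Theorem 1.1 gives the following.

**Corollary 6.2.** *With $T$ as in (1), $(k,z)$-clustering of such curves has $\varepsilon$-coresets of size $O(kD\ell\log(\ell n)\,\varepsilon^{-2}\log k\cdot T^{z-1}\log T)$.*

## 7 A Brief Remark on the Hypotheses

**Very Small Error.** For fixed, sufficiently large $d$, Theorem 1.2 shows that $m^*$ is the right size down to $\varepsilon=k^{-\Omega(d)}$. The following bound, proved in Appendix A.2, shows that it ceases to be so below some larger power of $1/k$.

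**Proposition 7.1.** *If balls have VC dimension at most $d$, there is an $\varepsilon$-coreset of size $O_d\big(k^5\varepsilon^{-2+2^{-d-3}}\big)$.*

**The Ground Set.** As in [9], we measured the VC dimension on $P$. By Lemma 5.2, Theorem 1.2 also holds with the VC dimension measured on all of $X$, provided that in addition $d\ge\gamma_0\log T$.

For $k$-means, this extra condition is necessary up to the constant. If balls have VC dimension $d$ on $X$, then the pseudo-dimension is at most their dual VC dimension, which is below $2^{d+1}$ [1]. Theorem 1.3 then gives coresets of size $O(2^dk\varepsilon^{-2}\log k)$.

## A Omitted Proofs

### A.1 Proof of Theorem 1.3

For the upper bound, take $T=\min(\varepsilon^{-1},2k^{1/\max(z,2)})$, $\Lambda=\max(1,T^{z-2})$ and $m=\lceil\gamma\Lambda kd\varepsilon^{-2}\log k\rceil$. If $T<\varepsilon^{-1}$, then $k/T^2\le\Lambda$, so Lemma 2.1 applies. By (8) and the proof of Theorem 1.1, it suffices to show $\Gamma(\mu_m,\theta)\lesssim\theta$ for $\theta=\varepsilon\sqrt{2m/\pi}$. By Lemma 4.2, we may replace $\mu_m$ by the empirical measure $\nu$ of $n$ points, where $d\le n\le k^{O(1)}d$.

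We use different slices. For $s\in(0,1)$, put
$$f_{\mathcal S,s}(i)=\sum_{l=0}^\infty z(l+s)^{z-1}h_i\big(x_i,(l+s)r_i\big).$$
By (4), $G_{\mathcal S}(p_i)=\int_0^1f_{\mathcal S,s}(i)\,ds$. By (2), at most one summand is nonzero, and it has $l+s\le2v_{\mathcal S}(p_i)^{1/z}$. Hence $f_{\mathcal S,s}(i)^2\lesssim\Lambda v_{\mathcal S}(p_i)$.

For fixed $s$, only $n'\le n(T+2)$ pairs $(p_i,(l+s)r_i)$ matter. By the pseudo-dimension bound and (F1), each center induces one of at most $(en'/d)^d$ patterns on them. Each of the numbers $\kappa D_j$ and $D_j/\kappa$ compares with their thresholds in one of at most $n'+1$ ways. So there are $\exp(O(kd\log k))$ slices. Applying (6) as in Lemma 4.1 gives $\Gamma(\nu,\theta/8)\lesssim\Lambda kd\log k/\theta\lesssim\theta$.

For the lower bound, repeat the proof of Theorem 1.2 with $L=1$. Take $\tau=1$ if $z\le2$, and $\tau=\max(1,\min(\varepsilon^{-1},k^{1/z})/\gamma)$ otherwise. Again $K\ge3k/4$. Both dimensions are at most $d$ by Lemma 5.2, and $|P|\gtrsim\tau^{z-2}kd\varepsilon^{-2}\log k$. ∎

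### A.2 Proof of Proposition 7.1

We combine the halving method of [20] with a ring decomposition in the style of [5]. By (2), it suffices to treat each cluster $C$ of $\mathcal A$ separately. Let $a$ be its center and $\rho(p)=\mathrm{dist}(p,a)$. A cluster of cost zero is a single point. Otherwise, normalize weights and distances so that $w(C)=w(\rho^z\mathbf 1_C)=1$. We need error $O(\varepsilon)(1+\Delta^z)$, where $\Delta=\mathrm{dist}(a,\mathcal S)$.

**Halving.** Put $D=2^{d+1}$ and $\beta=2-2/(2D+1)$. We claim that for $R\subseteq C$ and $0<\delta\le1$, there are nonnegative weights on $O_d((k/\delta)^\beta)$ points of $R$ with two properties:

- They preserve $w(R)$ and $w(\rho^z\mathbf 1_R)$ exactly.
- They preserve the weight of $R$ inside every union of $k$ balls up to $\delta w(R)$.

First approximate the weights by a uniform multiset whose size is a large power of two. Balls have dual VC dimension below $D$ [1]. So by [7], any even number $n$ of points has a perfect matching in which each ball separates $O_d(n^{1-1/D}\log n)$ pairs. A union of $k$ balls separates at most $k$ times as many, and such unions have $n^{O(kd)}$ traces.

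By Hoeffding's inequality, we can keep one point of each pair so that the fraction of points in every union changes by $O_d(kn^{-1/2-1/(4D)})=O_d(kn^{-1/\beta})$. Under repeated halving these errors form a geometric series, so we may halve down to the claimed size.

At each step the complementary half is equally good. In the initial rounding, the leftover weight can be sent to a point of largest or of smallest $\rho$. So we can run the process once without decreasing $w(\rho^z\mathbf 1_R)$ and once without increasing it. A convex combination of the two results proves the claim.

**Blocks.** Keep the point $a$ unchanged if it lies in $C$. Define the *mass* $\pi(R)=w(R)+w(\rho^z\mathbf 1_R)$, and put $\phi=\varepsilon/(k\log\varepsilon^{-1})$. Greedily merge consecutive rings $\{2^b\le\rho<2^{b+1}\}$ into $O(1/\phi)$ blocks, each of which is a single ring or has mass at most $2\phi$. Apply the claim to each block $R$ with $\delta=\min(1,\phi/\pi(R))$. Since $\beta\ge1$, this keeps $O_d((k/\phi)^\beta)$ points. Summing over the clusters gives the stated size.

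**Error.** We have $x_p^z\lesssim\Delta^z+\rho(p)^z$. So on a block of mass at most $2\phi$, the old and new costs are both $O(\phi)(1+\Delta^z)$. On a single ring, integrating over radii bounds the error by $\delta w(R)\max_{p\in R}x_p^z\lesssim\phi(1+\Delta^z)$.

Call a block *active* if it contains a point $p$ with $\varepsilon\rho(p)\le\mathrm{dist}(c,a)\le\rho(p)/\varepsilon$ for some $c\in\mathcal S$. There are $O(k\log\varepsilon^{-1})$ active blocks, so their total error is $O(\varepsilon)(1+\Delta^z)$.

For $p$ in any other block, either $\Delta<\varepsilon\rho(p)$ and $x_p=(1\pm\varepsilon)\rho(p)$, or $\Delta>\rho(p)/\varepsilon$ and $x_p=(1\pm\varepsilon)\Delta$. In both cases $x_p^z=(1\pm O(\varepsilon))(\Delta^z+\rho(p)^z)$. The weighted sum of $\Delta^z+\rho^z$ is preserved exactly on each block. So these blocks also contribute error $O(\varepsilon)(1+\Delta^z)$. ∎

## References

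1. P. Assouad. Densité et dimension. *Ann. Inst. Fourier*, 1983.
2. N. Bansal, V. Cohen-Addad, M. Prabhu, D. Saulpic, C. Schwiegelshohn. Sensitivity sampling for $k$-means: worst case and stability optimal coreset bounds. *FOCS*, 2024.
3. A. Blumer, A. Ehrenfeucht, D. Haussler, M. Warmuth. Learnability and the Vapnik–Chervonenkis dimension. *J. ACM*, 1989.
4. N. Bousquet, S. Thomassé. VC-dimension and Erdős–Pósa property. *Discrete Math.*, 2015.
5. V. Braverman, V. Cohen-Addad, S. Jiang, R. Krauthgamer, C. Schwiegelshohn, M. Toftrup, X. Wu. The power of uniform sampling for coresets. *FOCS*, 2022.
6. F. Brüning, A. Driemel. Simplified and improved bounds on the VC-dimension for elastic distance measures. Preprint, 2023.
7. B. Chazelle, E. Welzl. Quasi-optimal range searching in spaces of finite VC-dimension. *Discrete Comput. Geom.*, 1989.
8. S.-W. Cheng, H. Huang. Solving Fréchet distance problems by algebraic geometric methods. *SODA*, 2024.
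9. V. Cohen-Addad, A. Draganov, M. Russo, D. Saulpic, C. Schwiegelshohn. A tight VC-dimension analysis of clustering coresets with applications. arXiv:2501.06588.
10. V. Cohen-Addad, K. G. Larsen, D. Saulpic, C. Schwiegelshohn. Towards optimal lower bounds for $k$-median and $k$-means coresets. *STOC*, 2022.
11. V. Cohen-Addad, K. G. Larsen, D. Saulpic, C. Schwiegelshohn, O. A. Sheikh-Omar. Improved coresets for Euclidean $k$-means. *NeurIPS*, 2022.
12. M. Csikós, A. Kupavskii, N. Mustafa. Optimal bounds on the VC-dimension. arXiv:1807.07924. Journal version in *JMLR* 20, 2019.
13. D. Eisenstat, D. Angluin. The VC dimension of $k$-fold union. *Inf. Process. Lett.*, 2007.
14. D. Feldman, M. Langberg. A unified framework for approximating and clustering data. *STOC*, 2011.
15. J. Hu, L. Huang, J. Li, B. Xu. Tight coreset bounds for $(k,z)$-clustering in Euclidean and doubling metrics. arXiv:2610.34373.
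16. L. Huang, J. Li, X. Wu. On optimal coreset construction for Euclidean $(k,z)$-clustering. *STOC*, 2024.
17. M. Langberg, L. Schulman. Universal $\varepsilon$-approximators for integrals. *SODA*, 2010.
18. H. Le, C. Wulff-Nilsen. VC set systems in minor-free (di)graphs and applications. *SODA*, 2024.
19. T. Liang, A. Rakhlin, K. Sridharan. Learning with square loss: localization through offset Rademacher complexity. *COLT*, 2015.
20. J. Matoušek, E. Welzl, L. Wernisch. Discrepancy and approximations for bounded VC-dimension. *Combinatorica*, 1993.
21. A. Munteanu, M. Russo, D. Saulpic, C. Schwiegelshohn. Terminal dimension reduction for time series with applications. arXiv:2607.09490.
22. M. Prabhu, C. Schwiegelshohn, S. Shyam. The price of capacities for clustering coresets. arXiv:2612.07399.
23. R. Vershynin. *High-Dimensional Probability*. Cambridge University Press, 2018.
24. R. Vitale. Some comparisons for Gaussian processes. *Proc. Amer. Math. Soc.*, 2000.
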